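# Unitarizing measures for the Virasoro algebra: a complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Highest weight representations of Diff(S¹) are realized in reproducing kernel spaces of holomorphic functionals on univalent functions. We determine exactly when the inner product is given by a measure. Apart from the trivial representation, this happens if and only if $c\ge25$ and either $h=0$ or $h\ge \frac12+\frac1{48}\big(c-13-\sqrt{(c-1)(c-25)}\big)$.

## 1. The problem and the result

Let $\mathcal S$ be the compact space of univalent functions $f(z)=z+a_2z^2+\cdots$ on the unit disc $\mathbb D$. It compactifies $\mathrm{Diff}(S^1)/S^1$. Let $\mathcal P=\mathbb C[a_2,a_3,\dots]$, with $\deg a_n=n-1$. Write $g=1/f=z^{-1}+g_0+g_1z+\cdots$, and let $Sf$ be the Schwarzian derivative.

For a Laurent polynomial $v$, let $R$ be the unique polynomial with $R(0)=0$ such that
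$$\delta_vg:=vg'-R(g)$$
is holomorphic at $0$. This defines a derivation $\delta_v$ of $\mathcal P$. Put
$$\omega_v=\operatorname{Res}_0\,v\Big(h\,(f'/f)^2+\frac c{12}Sf\Big),\qquad L_n=\delta_{z^{n+1}}+\omega_{z^{n+1}} .$$
These are the Kirillov–Neretin operators [K, AN, N]. They satisfy
$$[L_n,L_m]=(n-m)L_{n+m}+\tfrac c{12}(n^3-n)\delta_{n+m,0}.$$
The submodule $\mathcal P_{c,h}$ generated by $1$ is the irreducible module of highest weight $(c,h)$. When it is unitary, its completion is the Hilbert space whose reproducing kernel Neretin computed in [N].

**Definition.** A probability measure $\mu$ on $\mathcal S$ is *unitarizing* for $(c,h)\in\mathbb R^2$ if
$$\int (L_nP)\,\overline{P'}\,d\mu=\int P\,\overline{L_{-n}P'}\,d\mu\qquad(n\in\mathbb Z,\ P,P'\in\mathcal P_{c,h}).$$

Such a measure exhibits Neretin's kernel as a Bergman kernel. Deciding when one exists is the analogue for Diff(S¹) of finding the holomorphic discrete series and the Hardy spaces of a Hermitian Lie group. The problem was posed by Airault and Malliavin [AM, M], following Kirillov [K]. The Möbius-invariant case $h=0$ is the form discussed in [AMT, AB].

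For $c\ge25$, write $c=1+6(b+b^{-1})^2$ with $0<b\le1$, and set
$$h_*(c)=\frac12+\frac{b^2}4=\frac12+\frac{c-13-\sqrt{(c-1)(c-25)}}{48}.$$

**Theorem.** *Let $(c,h)\ne(0,0)$. A unitarizing measure exists if and only if*
$$c\ge25\qquad\text{and}\qquad h\in\{0\}\cup[h_*(c),\infty).$$
*For $h>0$ it is unique. For $h=0$ the law of $Sf$ is unique.*

With $\kappa=4b^2$, the number $2h_*=1+\kappa/8$ is the dimension of SLE$_\kappa$.

**Previous results.** Baverez and Jego [BJ, Theorem 1.2] proved that the welding of the SLE$_\kappa$ loop satisfies the unitarizing integration by parts formula with $c\ge25$ and $h=1$; see also [C, CHY]. Tilting that law by the electrical thickness shifts $h$, and by a formula of Ang and Sun [AS] the tilt has finite mass exactly when $h>h_*$. In that open range I therefore claim only a new construction, which does not use the loop measure. The divergence of this particular tilt does not rule out other measures, as the cases $h=h_*$ and $h=0$ show.

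**What is new.** To my knowledge, the following were open:

- nonexistence for every $c<25$;
- nonexistence in the gap $0<h<h_*$;
- existence at the endpoint $h_*$ and at the isolated point $h=0$.

Neretin [N, §1.3] notes the lack of explicit models for $0\le h<(c-1)/24$. Since $h_*\le3/4$, the theorem gives an $L^2$ model on part of this range for every $c\ge25$.

## 2. Preliminaries

### 2.1. The modules

For $n\ge1$, $L_n$ is the derivation $f\mapsto z^{n+1}f'$. By triangularity, only constants are killed by all these derivations.

Let $c>1$. The Kac determinant and the vacuum character [KR] give $\mathcal P_{c,h}=\mathcal P$ for $h>0$ and $\mathcal P_{c,0}=\mathbb C[g_1,g_2,\dots]$. Let $\langle\,,\rangle_h$ be the invariant Hermitian form with $\langle1,1\rangle_h=1$. For $h>0$ its entries are rational in $(c,h)$, with no poles in this region.

A measure is unitarizing exactly when its $L^2$ product on $\mathcal P_{c,h}$ is $\langle\,,\rangle_h$. The Stone–Weierstrass theorem now gives the uniqueness assertions. It also gives rotation invariance of $\mu$ when $h>0$, since different degrees are orthogonal.

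Call $v$ *real* if it is tangent to the unit circle, and put $D_v\Phi=\frac d{d\epsilon}\Phi(g+\epsilon\,\delta_vg)|_{\epsilon=0}$, with $\epsilon$ real. The unitarizing property is equivalent to
$$\int\big(D_v\Phi+2\operatorname{Re}(\omega_v)\,\Phi\big)\,d\mu=0\tag{1}$$
for all real $v$ and all $\Phi=P\overline{P'}$. By truncation of Taylor series and polynomial approximation in $C^1$, (1) extends to smooth functions of finitely many values and derivatives of $g-1/z$. If $h=0$, these functions must be unchanged when a constant is added to $g$.

### 2.2. Classical estimates

A *test functional* is a map $\xi(\sum u_nz^n)=\sum_{n\ge1}\xi_nu_n$ with $\xi_n$ exponentially decaying. An example is $\varepsilon_z(u)=u(z)-u(0)$. For a holomorphic map $F:\mathbb D\to\mathbb D$, let $(F_*\xi)(u)=\xi(u\circ F)$. Put
$$\langle\xi,\eta\rangle=\sum_{n\ge1}\frac{\xi_n\bar\eta_n}{2n},\qquad\text{so that}\qquad\langle\varepsilon_z,\varepsilon_w\rangle=-\tfrac12\log(1-z\bar w).$$
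This product is invariant under automorphisms of $\mathbb D$. Throughout,
$$\ell=-\log(1-|z|^2),\qquad Y=\log\frac{f(z)}z=\sum y_nz^n,\qquad C_f(z,w)=-\frac12\log\frac{f(z)-f(w)}{z-w}.$$
Note that $\xi\otimes\xi$ kills functions of one variable, and that $\varepsilon_z\otimes\varepsilon_z(C_f)=-\frac12\log(z^2f'/f^2)$.

We use the distortion bound $|zf'/f|\le\frac{1+|z|}{1-|z|}$, the Kraus–Nehari bound $|Sf|\le6e^{2\ell}$, and the inequalities of Grunsky and Milin [D]:
$$|\xi\otimes\xi(C_f)|\le\langle\xi,\xi\rangle,\qquad\sum n|y_n|^2r^n\le4\log\frac1{1-r}+2.\tag{2}$$
They imply that, uniformly on $\mathcal S$,
$$(1-|z|)Y'(z)\ \text{is bounded, and its quadratic mean on }|z|=r\text{ tends to }0\text{ as }r\to1.\tag{3}$$

### 2.3. The free field

Write $c=1+6Q^2$ and $h=(Q^2-k^2)/4$, with $Q\ge0$ and $k\in\mathbb R\cup i\mathbb R$. Give $\mathcal F=\mathbb C[u_1,u_2,\dots]$ the inner product determined by $(e_\xi,e_\eta)=e^{\langle\xi,\eta\rangle}$, where $e_\xi=e^{\xi(u)}$ is a generating function. For $n\ge1$ let
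$$A_n=\tfrac12\partial_{u_n},\qquad A_{-n}=-nu_n=-A_n^*,\qquad A_0=-k/2.$$
The usual boson representation of weight $(c,h)$ is
$$L^k_n=-\sum_j:\!A_jA_{n-j}\!:+\,QnA_n+\tfrac{Q^2}4\delta_{n,0},\qquad (L_n^k)^*=L_{-n}^{-\bar k}.$$
Following the Gaussian realization in [N], define $\Pi_k:\mathcal F\to\mathcal P$ by $\Pi_ke_\xi=W_\xi^k$, where
$$W^k_\xi(f)=\exp\Big(\xi(m_f)+\tfrac12\,\xi\otimes\xi(C_f)\Big),\qquad m_f=\frac Q2\log\frac{zf'}f+\frac k2\log\frac fz .$$

**Lemma 1.** *The map $\Pi_k$ intertwines $L_n^k$ and $L_n$. If $c>1$ and $h>0$, it is bijective and $\langle\Pi_kx,\Pi_{-\bar k}y\rangle_h=(x,y)$.*

*Proof.* The map preserves degree. For $n\ge1$, differentiating $m_f$ and $C_f$ gives
$$L_nW^k_\xi=\Big(\sum_jj\xi_{j+n}\partial_{\xi_j}+\frac{Qn+k}2\xi_n-\frac14\sum_{j=1}^{n-1}\xi_j\xi_{n-j}\Big)W^k_\xi .$$
The same operator applied to $e_\xi$ gives $L_n^ke_\xi$. By induction on degree and the commutation relations, $\Pi_kL^k_{-n}x-L_{-n}\Pi_kx$ is killed by every $L_m$ with $m\ge1$. It has no constant term, so it vanishes.

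For $c>1$ and $h>0$, both modules are the irreducible Verma module. The two pairings are then invariant and normalized, hence equal. ∎

Thus a unitarizing measure with $c>1$ and $h>0$ satisfies
$$\int W_\xi^k\,\overline{W_\eta^{-\bar k}}\,d\mu=e^{\langle\xi,\eta\rangle}.\tag{4}$$
This holds for all test functionals, because the expansions and truncations of $W_\xi^k$ converge uniformly on $\mathcal S$.

### 2.4. Multiplicative chaos

Let $\phi$ be the centered Gaussian harmonic function on $\mathbb D$ with covariance $-2\log|1-z\bar w|$. For $0<a<1$, set
$$M^a_r(d\theta)=(1-r^2)^{a^2}e^{a\phi(re^{i\theta})}\,\frac{d\theta}{2\pi}.$$
As $r\to1$, these measures converge weakly in probability to a nonzero measure $M^a$ without atoms. Their total masses converge in $L^1$, and each negative moment of the total mass stays bounded [RV, Sha].

We write $M(\psi)=\int\psi\,dM$. We also use the Fyodorov–Bouchaud formula, proved by Remy [R]:
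$$\mathbb E\,M^a(1)^p=\frac{\Gamma(1-pa^2)}{\Gamma(1-a^2)^p}\qquad(p<a^{-2}).\tag{5}$$

## 3. Existence for $h\ge h_*$

Let $Q=b+b^{-1}$ with $0<b\le1$. For a univalent $F:\mathbb D\to\mathbb D$ with $F(0)=0$, define
$$T_FP(f)=P\big(f\circ F/F'(0)\big).$$
This operator does not raise degree. We construct a random $F$ that preserves $\langle\,,\rangle_h$ on average, and then iterate it.

**A Loewner flow.** Let $X$ be a standard Brownian motion started at $x\in(0,\pi b)$, and let $\tau$ be its exit time from this interval. Put $\theta=2X/b$. Take $V_0$ independent of $X$ and uniform on the circle, and set
$$V_t=V_0\exp\Big(i\int_0^t\cot\frac{\theta_s}2\,ds\Big),\qquad U_t=V_te^{i\theta_t}.$$
The integral converges absolutely up to time $\tau$, because the Green function of the interval vanishes linearly at the endpoints. Solve
$$\partial_tF_t=-F_t\,\frac{U_t+F_t}{U_t-F_t},\qquad F_0(z)=z.$$
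Each $F_t$ is a univalent self-map of $\mathbb D$, with $F_t(0)=0$ and $F_t'(0)=e^{-t}$.

**A martingale.** The next computation is a radial form of Sheffield's reverse coupling [She]. Let $p=F_t/(U_t-F_t)$. Itô's formula gives
$$d\log\frac{F_t}z=-(1+2p)\,dt,\qquad d\log\frac{zF_t'}{F_t}=-2p(1+p)\,dt,$$
$$d\log\frac{1-F_t/U_t}{1-F_t/V_t}=ip\,d\theta+2(1+b^{-2})\,p(1+p)\,dt,$$
$$d\,\xi\otimes\xi(C_{F_t})=\xi(p)^2dt,\qquad d\langle F_{t*}\xi,F_{t*}\eta\rangle=-\xi(p)\overline{\eta(p)}\,dt.$$
Take $k=i\nu$ with $\nu\ne0$ real, so that $h=(Q^2+\nu^2)/4$. Then
$$n_t:=m_{F_t}+\frac b2\log\frac{1-F_t/U_t}{1-F_t/V_t}$$
satisfies $d\xi(n_t)=i\xi(p)(dX-\nu\,dt)$. Hence, when $X$ is given drift $\nu$,
$$\mathcal M_t=\exp\Big(\xi(n_t)+\overline{\eta(n_t)}+\tfrac12\xi\otimes\xi(C_{F_t})+\tfrac12\overline{\eta\otimes\eta(C_{F_t})}+\langle F_{t*}\xi,F_{t*}\eta\rangle\Big)$$
is a local martingale. Its Taylor coefficients in $\xi,\bar\eta$ are bounded, since $e^tF_t\in\mathcal S$.

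At time $0$, the coefficients of $n_0$ are $O(x)$ and have mean zero. So $\mathbb E\mathcal M_0=e^{\langle\xi,\eta\rangle}+O(x^2)$, coefficient by coefficient.

At time $\tau$ we have $U_\tau=V_\tau$. The chain rule gives $T_FW^k_\xi=W^k_\xi(F)\,W^k_{F_*\xi}$. By Lemma 1,
$$\mathcal M_\tau=\langle T_{F_\tau}W^k_\xi,T_{F_\tau}W^k_\eta\rangle_h .$$
Optional stopping and Girsanov's formula now give, for driftless $X$ and all $P,P'\in\mathcal P$,
$$\mathbb E_x\Big[e^{\nu X_\tau-\nu^2\tau/2}\langle T_{F_\tau}P,T_{F_\tau}P'\rangle_h\Big]=e^{\nu x}\langle P,P'\rangle_h+O(x^2).$$

**An invariant step.** Subtract the same identity for $-\nu$, which has the same $h$. The paths exiting at $0$ cancel. Let $\rho_x$ be the law of $(\tau,e^\tau F_\tau)\in[0,\infty)\times\mathcal S$ conditioned on $X_\tau=\pi b$, an event of probability $x/\pi b$. Writing $F=F_\tau$, we obtain
$$\lim_{x\to0}\int e^{-\nu^2\tau/2}\langle T_FP,T_FP'\rangle_h\,d\rho_x=\frac{\pi b\nu}{\sinh\pi b\nu}\,\langle P,P'\rangle_h .$$
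The case $P=P'=1$ gives tightness as $x\to0$. The integrands are bounded and continuous, so a subsequential limit $\rho$ satisfies
$$\int e^{-\nu^2\tau/2}\langle T_FP,T_FP'\rangle_h\,d\rho=\frac{\pi b\nu}{\sinh\pi b\nu}\,\langle P,P'\rangle_h.\tag{6}$$
Letting $\nu\to\infty$ with $P=P'=1$ shows that $\tau>0$ almost surely.

As a function of $\nu^2=4h-Q^2$, the factor $\pi b\nu/\sinh\pi b\nu$ is holomorphic for $\operatorname{Re}\nu^2>-b^{-2}$. This is exactly the half-plane $\operatorname{Re}h>h_*$. By Landau's theorem on Laplace transforms of positive measures, $\int e^{-\nu^2\tau/2}d\rho$ converges there. The polynomials $T_FP$ have bounded degree and bounded coefficients, so (6) continues analytically to all real $h>h_*$.

**Iteration.** Fix $h>h_*$. Sample independent maps from the probability measure proportional to $e^{-\nu^2\tau/2}\rho$, and let $F^{(n)}$ be the composition of the first $n$. By (6),
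$$\mathbb E\,\langle T_{F^{(n)}}P,T_{F^{(n)}}P'\rangle_h=\langle P,P'\rangle_h.$$
Almost surely $\epsilon_n:=(F^{(n)})'(0)\to0$. The coefficients of $T_{F^{(n)}}P$ differ from those of the constant $P(F^{(n)}/\epsilon_n)$ by $O(\epsilon_n)$. Hence the laws of $F^{(n)}/\epsilon_n\in\mathcal S$ converge to a unitarizing measure.

Letting $h\downarrow h_*$ and using compactness of $\mathcal S$ gives a unitarizing measure at $h_*$. ∎

## 4. Passing between $h>0$ and $h=0$

Zooming in at a boundary point removes the dependence on $h$.

**Proposition 2.** *Suppose a unitarizing measure $\mu$ exists for some $c>1$, $h>0$. Put $u^0=-Q\log(1-z)$. Then there is a probability measure $\mu_\infty$ on $\mathcal S$ with*
$$\int W^Q_\xi\,\overline{W^Q_\eta}\,d\mu_\infty=\exp\Big(\langle\xi,\eta\rangle+\xi(u^0)+\overline{\eta(u^0)}\Big).\tag{7}$$
*This measure is unitarizing for $(c,0)$.*

*Proof.* Define the Koebe transform
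$$f^r=\frac{f\circ\psi_r-f(-r)}{(1-r^2)f'(-r)},\qquad\psi_r(z)=\frac{z-r}{1-rz}.$$
Since $m_f=\frac Q2\log f'+\frac{k-Q}2Y$, we have
$$W^k_{\psi_{r*}\xi}(f)=W^Q_\xi(f^r)\,\exp\xi\Big(Q\log(1-rz)+\frac{k-Q}2\,Y\circ\psi_r\Big).$$
By (3) and rotation invariance, $\xi(Y\circ\psi_r)$ is uniformly bounded and tends to $0$ in $L^2(\mu)$ as $r\to1$. Apply (4) to $\psi_{r*}\xi$ and $\psi_{r*}\eta$. Any subsequential limit $\mu_\infty$ of the laws of $f^r$ then satisfies (7).

Let $\Theta x(u)=x(u+u^0)$. Then (7) says that $\int\Pi_Qx\,\overline{\Pi_Qy}\,d\mu_\infty=(\Theta x,\Theta y)$. Conjugation by $\Theta$ replaces $A_{-j}$ by $A_{-j}-Q$ for $j\ge1$. With $H_j=\frac12(1+\operatorname{sgn}j)$, this gives
$$\Theta L_n^Q\Theta^{-1}=L^0_n+2Q\sum_{j\ne0}H_{j-n}A_j-\tfrac{Q^2}4\delta_{n,0}.$$
So, for $P=\Pi_Qx$ and $P'=\Pi_Qy$,
$$\int\big(L_nP\,\overline{P'}-P\,\overline{L_{-n}P'}\big)d\mu_\infty=2Q\sum_{j\ne0}(A_j\Theta x,\Theta y).$$
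The right side does not depend on $n$. Therefore the operators $K_n=L_n-L_0$ satisfy $K_n^*=K_{-n}$ on $\mathcal P_{c,0}\subset\Pi_Q\mathcal F$.

We finish with an argument like one in [CTW]. Since $h=0$, we have $K_n1=0$ for $n\ge1$. The vectors $K_{-n_1}\cdots K_{-n_j}1$ with $n_i\ge1$ span $\mathcal P_{c,0}$, by induction on degree. Hence there is only one normalized Hermitian form with $K_n^*=K_{-n}$, namely $\langle\,,\rangle_0$. ∎

The converse is a Patterson–Sullivan construction.

**Proposition 3.** *If $c>1$ and $(c,0)$ has a unitarizing measure $\mu$, then so does $(c,h)$ for some $h\in(0,1]$.*

*Proof.* On pairs $(f,z)$ with $\ell\ge1$, consider the measures
$$\lambda_h=|g'(z)|^{2h}(1-|z|^2)^{2h-2}\,dA(z)\,d\mu(f),$$
where $dA$ is area. Let $\beta(h)=\inf\{s:\int e^{-s\ell}d\lambda_h<\infty\}$. By (2), $\big|\log|z^2g'|\big|\le\ell$, so $\beta$ is continuous. We have $\beta(0)=1$. Also $\beta(1)\le0$, because $g$ is univalent and uniformly bounded on $\{\ell\ge1\}$. Fix $h\in(0,1]$ with $\beta(h)=0$.

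Let $\chi_0$ be a smooth cutoff equal to $0$ for $\ell\le1$ and to $1$ for $\ell\ge2$. For $0<\epsilon<1$, put
$$\chi(\ell)=\chi_0(\ell)\,e^{\epsilon\min(\ell,\,2T-\ell)}.$$
The mass $Z=\int\chi\,d\lambda_h$ is finite and tends to infinity with $T$. Choose $T$ so that $Z\ge1/\epsilon$. Let $\mu_\epsilon$ be the law of the germ
$$f_{[z]}=\frac1{g-g(z)}$$
under $Z^{-1}\chi\lambda_h$. This germ is univalent on the disc of radius $|z|$, and $|z|\to1$ in probability as $\epsilon\to0$. So the $\mu_\epsilon$ have a subsequential limit carried by $\mathcal S$.

For real $v$, move $g$ with velocity $\delta_vg=vg'-R(g)$ and move $z$ with velocity $-v(z)$. Then $f_{[z]}$ moves by $\delta_v$, and the velocity of $z$ has divergence $-2\operatorname{Re}v'(z)$. The rates of change of $\log g'(z)$ and of $\log(1-|z|^2)$ are, respectively,
$$v'(z)-R'(g(z))\qquad\text{and}\qquad-\operatorname{Re}v'(z)+O(1-|z|).$$
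The second formula uses that $v$ is tangent to the circle. Moreover,
$$-R'(g(z))=\operatorname{Res}_0\,v\,(f_{[z]}'/f_{[z]})^2,\qquad Sf_{[z]}=Sf.$$

Apply (1) in $f$, and ordinary integration by parts in $z$, to $\Phi(f_{[z]})|g'(z)|^{2h}(1-|z|^2)^{2h-2}\chi(\ell)$. There is no boundary term, since $\ell$ has bounded velocity and $Z<\infty$. The terms in $\operatorname{Re}v'$ cancel, because $2h-(2h-2)-2=0$. What remains is (1) for $\mu_\epsilon$ and the weight $(c,h)$, with error
$$O\big(\epsilon+Z^{-1}+\mathbb E(1-|z|)\big).$$
This tends to zero, so the limit measure is unitarizing. ∎

## 5. Necessity of $c\ge25$

Let $\mu$ be unitarizing for $(c,h)\ne(0,0)$. Unitarity forces $c>0$ and $h\ge0$ [KR].

**Step 1: $c\ge2$.** The coefficient of $z^n$ in $z^2\big(h(f'/f)^2+\frac c{12}Sf\big)$ is $L_{-n}1$. For $n\ge1$ its squared norm is $2nh+\frac c{12}(n^3-n)$. So the mean square of this function, over $\mu$ and the circle $|z|=r$, is asymptotic to $\frac c2e^{4\ell}$. By (3) and the Kraus–Nehari bound, it is at most $(\frac{c^2}4+o(1))e^{4\ell}$. Hence $c\ge2$.

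By Propositions 2 and 3, we now have a measure $\mu_\infty$ satisfying (7). The idea of the remaining steps is that, for $Q<2$, the map $f$ would have to blow up at typical points of a chaos measure. Univalence forbids this.

**Step 2: a Gaussian field.** Sample $f$ from $\mu_\infty$. Given $f$, let $\gamma$ be the centered Gaussian field on $\mathbb D$ with covariance
$$2\operatorname{Re}\big(\varepsilon_z\otimes\varepsilon_w(C_f)+\langle\varepsilon_z,\varepsilon_w\rangle\big).$$
This smooth kernel is positive semidefinite by Grunsky's inequality. Put
$$\phi(z)=\gamma(z)+Q\log|(1-z)^2f'(z)|.$$
For $\xi=\sum t_j\varepsilon_{z_j}$ with real $t_j$,
$$\mathbb E\big[e^{\sum t_j\phi(z_j)}\,\big|\,f\big]=\big|W^Q_\xi(f)\,e^{-\xi(u^0)}\big|^2e^{\langle\xi,\xi\rangle}.$$
By (7), the unconditional expectation is $e^{2\langle\xi,\xi\rangle}$. So $\phi$ is exactly the Gaussian field of §2.4.

**Step 3: a lower bound on the growth of $f$.** Fix $0<a<\min(1,Q)$. Write $M_r=M_r^a$ and $y=\operatorname{Re}Y$, and evaluate all functions at $z=re^{i\theta}$.

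Gaussian integration by parts gives $\mathbb E\,M_r(\phi)=2a\ell$. We can also integrate by parts conditionally on $f$. The conditional variance of $\gamma(z)$ is $\ell-\log|f'|+2y$. Since $\mathbb EM_r$ is the uniform measure, $\log|1-z|$ contributes nothing. Therefore
$$2a\ell=\mathbb E\,M_r\big(Q\log|f'|+a(\ell-\log|f'|+2y)\big).$$
The distortion bound gives $\log|f'|\le\ell+y+\log4$. As $a<Q$, it follows that
$$(2a-Q)\,\ell\le(Q+a)\,\mathbb E\,M_r(y)+Q\log4.\tag{8}$$

**Step 4: an upper bound.** By Cauchy–Schwarz in Fourier coefficients and Milin's inequality, for $r\ge1/2$,
$$\frac{|M_r(y)|}{\ell}\le C\Big(\iint\frac{-\log|1-re^{i(\theta-\theta')}|}{\ell}\,M_r(d\theta)M_r(d\theta')\Big)^{1/2}.$$
The kernel is uniformly bounded and tends to zero locally uniformly off the diagonal. Since $M^a$ has no atoms, the right side tends to zero in probability. It is at most $C'M_r(1)$, which is uniformly integrable. So $\mathbb E\,M_r(y)=o(\ell)$.

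Now (8) gives $2a\le Q$ for every $a<\min(1,Q)$. Since $Q>0$, this forces $Q\ge2$, that is, $c\ge25$. ∎

## 6. The gap $0<h<h_*$

Let $Q=b+b^{-1}$ with $0<b\le1$. We show that a measure in the gap would make a certain integral both finite and infinite.

### 6.1. A mass transport bound

Put $J_f(z)=(1-|z|^2)|f'(z)|$.

**Lemma 4.** *If $\mu$ is unitarizing with $h>0$, then for $2h<s\le2$ and $q>2$,*
$$I(s,q):=\int\!\!\int_{1/2<|z|<1}J_f(z)^s|f(z)|^{-q}\,\frac{dA(z)}{(1-|z|^2)^2}\,d\mu<\infty .$$

*Proof.* The maps $f\mapsto f^{\tanh t}$ form the flow of $\delta_v$ for $v=z^2-1$, and $\omega_v=-2ha_2$. With $r=\tanh t$, we have $\frac d{dt}\log J_f(-r)=-2\operatorname{Re}a_2(f^r)$. Integrating (1) along the flow gives
$$\int\Phi(f^r)\,J_f(-r)^{2h}\,d\mu=\int\Phi\,d\mu.$$
Take $\Phi(f)=J_f(r)^s|f(r)|^{-q}$. We have $J_{f^r}(r)=1/J_f(-r)$ and $|f^r(r)|=|f(-r)|/J_f(-r)$. Rotation invariance then yields, for all real $s$ and $q$,
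$$I(s,q)=I(2h+q-s,\,q).$$

On $|z|\ge1/2$ we have $|f|\ge2/9$. The change of variables $w=f(z)$ therefore shows that $I(2,q)<\infty$ for $q>2$. Hence $I(2h+q-2,q)<\infty$. If $2h+q-2\le s\le2$, Hölder's inequality gives the claim. Increasing $q$ preserves finiteness. ∎

### 6.2. The invariant form as a chaos moment

For a test functional $\xi$, put $G_\xi(\theta)=2\operatorname{Re}\sum_n\xi_ne^{-in\theta}/n$. In particular, $G_{\varepsilon_z}=-2\log|1-ze^{-i\theta}|$.

**Lemma 5.** *Let $-Q<k<0$ and $h=(Q^2-k^2)/4$. There is a random probability measure $\sigma$ on the circle such that, as formal power series in $\xi,\bar\xi$,*
$$\langle W_\xi^k,W^k_\xi\rangle_h=e^{\langle\xi,\xi\rangle}\,\mathbb E\big[\sigma(e^{bG_\xi})^{k/b}\big].\tag{9}$$
*Moreover, for every $0<a<1$,*
$$\inf_{z\in\mathbb D}\ \mathbb E\Big[\sigma\big(|1-ze^{-i\theta}|^{-2ab}\big)^{k/b}\Big]>0.\tag{10}$$

*Proof.* First suppose $b<1$, and let $M=M^b$.

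*A loop equation.* Let $G$ be smooth and real, $v$ smooth, $p<1$, and $N=e^{bG}M$. We claim the following analogue of the Schwinger–Dyson equation for circular ensembles:
$$\mathbb E\big[N(1)^{p-1}N(v'+bvG')\big]=b^2(p-1)\,\mathbb E\Big[N(1)^{p-2}\!\iint\frac{v(\theta)-v(\theta')}2\cot\frac{\theta-\theta'}2\,dN\,dN\Big].\tag{11}$$

To prove it, put $N_r=e^{bG}M_r^b$. Integration by parts on the circle gives $N_r(v'+bvG'+bv\,\partial_\theta\phi)=0$. Multiply by $N_r(1)^{p-1}$, take expectations, and apply Gaussian integration by parts to $\partial_\theta\phi$. After symmetrization we get (11) for $N_r$, with $\cot(x/2)$ replaced by $2\partial_x\log|1-r^2e^{ix}|$.

The resulting kernels are uniformly bounded and converge locally uniformly off the diagonal. All terms are bounded by $CM_r^b(1)^p$, which is uniformly integrable. Since $M$ has no atoms, (11) follows.

*Proof of (9).* Take $p=k/b$ and $\Phi(G)=\mathbb E\,M(e^{bG})^p$. Let $\nabla_\psi$ be the derivative in the direction $\psi$, extended complex linearly, and let $\nabla_j=\nabla_{e^{ij\theta}}$. Then $\nabla_0\Phi=k\Phi$.

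For $v=e^{in\theta}$ with $n\ge1$, the kernel in (11) is $i\sum_{j=0}^ne^{ij\theta+i(n-j)\theta'}$ with the two end terms halved. Multiplied by $ip$, equation (11) becomes
$$\Big(\nabla_{ie^{in\theta}G'}-(Qn-k)\nabla_n+\sum_{j=1}^{n-1}\nabla_j\nabla_{n-j}\Big)\Phi=0.\tag{12}$$

Define a Hermitian form $B$ on $\mathcal F$ by $B(e_\xi,e_\xi)=e^{\langle\xi,\xi\rangle}\Phi(G_\xi)$. Multiplying the first argument by $ju_j$ acts on $\Phi$ as $\bar\xi_j/2+\nabla_{-j}$. Multiplying the second argument by $ju_j$ acts as $\xi_j/2+\nabla_j$. Substituting into the formula for $L_n^k$, we find that
$$B(L^k_ne_\xi,e_\xi)-B(e_\xi,L^k_{-n}e_\xi)$$
is $e^{\langle\xi,\xi\rangle}$ times the left side of (12). So $B$ is invariant.

Let $\sigma$ be $M/M(1)$ under the probability law tilted by $M(1)^p$. Then (9) follows from Lemma 1 and the uniqueness of the invariant form.

*Proof of (10).* Let $s=1-a$ and $\lambda=1+b^2(1-s)$. Use (11) with exponent $s$ and $v=\sin\theta$. The kernel is $\frac12(\cos\theta+\cos\theta')$, so
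$$\mathbb E\big[N(1)^{s-1}N(\lambda v'+bvG')\big]=0.$$
If $\varphi_t$ is the flow of $v$, then $\partial_t\log\varphi_t'=v'+v(\log\varphi_t')'$. Hence $\mathbb E\,M((\varphi'_t)^\lambda)^s$ is constant in $t$. The functions $\varphi_t'$ are Poisson kernels. Together with rotation invariance, this gives, for every arc $I$,
$$\mathbb E\,M(I)^s\le C|I|^{\lambda s}\,\mathbb E\,M(1)^s,$$
where $C$ is an absolute constant.

Put $Z_z=M(|1-ze^{-i\theta}|^{-2ab})$. Decompose the circle dyadically around $\arg z$ and use subadditivity of $x\mapsto x^s$. Since $\lambda-2ab\ge b(1-a)>0$, we get
$$\mathbb EZ_z^s\le C'\,\mathbb EM(1)^s.$$
Here $C'$ depends only on $a$ and on a positive lower bound for $b$. As $p=k/b<0$, Jensen's inequality and (5) give
$$\frac{\mathbb EZ_z^p}{\mathbb EM(1)^p}\ge\frac{(\mathbb EZ_z^s)^{p/s}}{\mathbb EM(1)^p}\ge\frac{\big(C'\,\Gamma(1-sb^2)\big)^{p/s}}{\Gamma(1-pb^2)}.$$
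This proves (10), with a bound that stays positive as $b\uparrow1$.

*The case $b=1$.* Keep $k$ fixed, let $b\uparrow1$, and take a subsequential limit in law of $\sigma$. Each coefficient of (9), and the bound (10) at each $z$, passes to the limit. ∎

### 6.3. The contradiction

Suppose $\mu$ is unitarizing with $0<h<h_*$. Put $k=-\sqrt{Q^2-4h}$. The condition $h<h_*$ says that $bk<-1$.

Formula (9) now computes $\int|W_\xi^k|^2d\mu$. This holds for finitely supported $\xi$ by real analyticity, and then for all test functionals by truncation. For $\xi=a\varepsilon_z$,
$$|W^k_\xi|^2=|f'(z)|^t\,|f(z)/z|^{-q},\qquad t=aQ-\frac{a^2}2,\quad q=a(Q-k-a).$$
At $a=b$ we have $t=2h_*>2h$ and $q=1-bk>2$. Choose $a<b$ so close to $b$ that $2h<t\le2$ and $q>2$. By Lemma 4, $I(t,q)<\infty$.

On the other hand, (9) and (10) give $\int|W^k_\xi|^2d\mu\ge c_0(1-|z|^2)^{-a^2/2}$ with $c_0>0$. Since $a(Q-a)<1$ for $a<b$,
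$$I(t,q)\ge c_1\int_{1/2}^1(1-r^2)^{a(Q-a)-2}\,dr=\infty .$$
This contradiction excludes the gap.

**Proof of the Theorem.** Section 3 gives existence for $c\ge25$ and $h\ge h_*$. Proposition 2 then gives existence for $c\ge25$ and $h=0$. Sections 5 and 6 exclude every other pair. Uniqueness was shown in §2.1. ∎

## 7. Two complements

**Measures on formal series.** *For $c\ge2$, the theorem is unchanged if $\mu$ is allowed to live on all formal series $z+a_2z^2+\cdots$, with $\mathcal P_{c,h}\subset L^2(\mu)$.*

To see this, take the unitary Fock module with $Q=0$ and $k=2i\sqrt h$. The map $x\otimes P\mapsto(\Pi_kx)P$ intertwines the unitary module $\mathcal F\otimes\mathcal P_{c-1,0}$ with $\mathcal P$ at weight $(c,h)$. Every nonzero submodule of $\mathcal P$ contains $1$, so the map kills the orthogonal complement of the submodule generated by $1\otimes1$. It is therefore a contraction onto $\mathcal P_{c,h}$.

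Apply it to $u_n\otimes1$ and $u_mu_n\otimes1$. The coefficients of $kY$, and the mixed coefficients of $C_f+\frac{k^2}4Y(z)Y(w)$, are bounded in $L^2(\mu)$. So, almost surely, $kY$ converges on $\mathbb D$ and $\log\frac{g(z)-g(w)}{z^{-1}-w^{-1}}$ converges on $\mathbb D^2$. Thus $g$ is univalent. If $h>0$, it also has no zeros, so $f\in\mathcal S$. If $h=0$, we can arrange this by changing the irrelevant constant $g_0$.

**Conformal blocks.** For $\Delta,\Delta'\in\mathbb C$, put
$$\Psi^{\Delta,\Delta'}(z)=f'(z)^\Delta\,(f(z)/z)^{h-\Delta-\Delta'}=\sum_N\Psi_Nz^N.$$
For $n\ge1$, differentiation gives $L_n\Psi_N=(h+N-n+n\Delta-\Delta')\Psi_{N-n}$. This is the recursion defining the operator product expansion of two primary fields. Hence, for $c\ge25$ and $h\ge h_*$, the normalized four-point Virasoro block with internal weight $h$ is
$$\mathcal B(z\bar w)=\int\Psi^{\Delta_1,\Delta_2}(z)\,\overline{\Psi^{\bar\Delta_3,\bar\Delta_4}(w)}\,d\mu .$$
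By compactness of $\mathcal S$, its series converges in the unit disc for every such $h$ and all complex external weights. For convergence results obtained from Liouville theory, see [GKRV, BGKRX].
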